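\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Multichannel Asymptotics of Nonlinear Schr\"odinger Equations without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger equation on $\R^d$, $d\geq1$, with a short-range time-dependent potential and a nonlinearity that is energy-subcritical and at least mass-critical. We prove that every solution bounded in $H^1$ is asymptotic to a free wave plus finitely many sublinearly spreading pieces, which travel with distinct constant velocities. This removes the radial hypothesis from the decomposition theorem of Liu and Soffer, and it proves the weak soliton resolution conjecture of Hassell, Jia and Wu. For radial solutions, and for localized interactions, we reduce the radius of the weakly localized part from $O(t^{1/2})$ to $o(t^{1/2})$. An example shows that this rate cannot be improved.
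\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns forward global solutions, in any dimension $d\geq 1$, of
\begin{equation}\label{eq}
\left\{\begin{aligned}
i\partial_t\phi+\Delta\phi&=f(t,|\phi|)\phi+V(t,x)\phi,\\
\phi(0)&=\phi_0\in H^1(\R^d),
\end{aligned}\right.
\end{equation}
with $f$ and $V$ real. By a solution we mean a distributional solution $\phi\in C([0,\infty);H^1)$ for which both terms on the right lie in $L^1_{loc}([0,\infty);L^2)$. Our hypotheses are as follows.

(H1) The solution is bounded: $E:=\sup_{t\geq0}\|\phi(t)\|_{H^1}<\infty$.

(H2) The function $f$ is continuous, and
\begin{equation}\label{fbound}
|f(t,u)|\leq C_f(u^{p_1}+u^{p_2}),\qquad \tfrac4d\leq p_1\leq p_2<\infty,\qquad (d-2)p_2<4.
\end{equation}

(H3) The potential term is of short range: for every $\epsilon>0$,
\[
\int_0^\infty\|V(t)\phi(t)\|_{L^2(|x|>\epsilon t)}\,dt<\infty .
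\]

{\bf The models covered.} Hypothesis (H2) allows pure powers of either sign, their sums, and saturated nonlinearities. In particular it allows the focusing cubic equation in $\R^3$. The solutions given by the usual $H^1$ theory \cite{Caz} are solutions in our sense, by their local Strichartz bounds and Sobolev embedding. Hypothesis (H3) holds if $|V|\lesssim\jx^{-\sigma}$ with $\sigma>1$. It is a condition along the given solution, so $V$ may itself depend on $\phi$. Energy need not be conserved.

The first theorem describes all such solutions.

\begin{thm}\label{T1}
Assume (H1)--(H3). There exist $\phi_+\in H^1$, finitely many distinct velocities $y_0=0,y_1,\dots,y_n\in\R^d$, and functions $w_0(t),\dots,w_n(t)$ bounded in $H^1$, such that
\begin{equation}\label{main}
\lim_{t\to\infty}\Big\|\phi(t)-e^{it\Delta}\phi_+-\sum_{j=0}^n w_j(t)\Big\|_{H^s}=0\qquad\text{for all }0\leq s<1.
\end{equation}
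Moreover:
\begin{enumerate}
\item $w_j(t)$ is supported in $|x-ty_j|\leq\varrho(t)$, where $\varrho(t)=o(t)$.
\item $e^{-it\Delta}\phi(t)\wto\phi_+$ weakly in $H^1$.
\item The limits $m_j=\lim\|w_j(t)\|_2^2$ exist, and $\|\phi_0\|_2^2=\|\phi_+\|_2^2+\sum_j m_j$.
\item For $j\geq1$ we have $m_j\geq m_*$, where $m_*>0$ depends only on $d,p_1,p_2,C_f,E$.
\end{enumerate}
\end{thm}

When the interaction is attached to the origin there is only one piece, and it is much narrower.

\begin{thm}\label{T2}
Assume (H1) and (H2). Let $\alpha\in[\frac12,1)$ and $s\in\{0,1\}$. Suppose that for each $\epsilon>0$ there is an $R$ such that
\begin{equation}\label{Valpha}
\int_0^\infty\|V(t)\phi(t)\|_{H^s(|x|>R+\epsilon t^\alpha)}\,dt<\infty.
\end{equation}
Suppose also that one of the following holds.
\begin{enumerate}
\item[(i)] $f=0$.
\item[(ii)] $d\geq2$, $p_1>4/d$, and $\phi$ is radial. If $s=1$, then $f$ is also $C^1$ in $u>0$ and $u\partial_uf$ obeys the bound \eqref{fbound}.
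\end{enumerate}
Then, for every $\epsilon>0$,
\begin{equation}\label{radius}
\lim_{t\to\infty}\|\phi(t)-e^{it\Delta}\phi_+\|_{H^s(|x|>\epsilon t^\alpha)}=0 .
\end{equation}
Hence $\|\phi(t)-e^{it\Delta}\phi_+-\phi_{wl}(t)\|_{H^s}\to0$ for some $\phi_{wl}(t)$ that is bounded in $H^1$ and supported in a ball about the origin of radius $o(t^\alpha)$.
\end{thm}

For instance, if $|V|+|\nabla V|\lesssim\jx^{-\sigma}$ with $\sigma>2$, we may take $\alpha=\frac12$ and $s=1$. The decomposition then holds in $H^1$, with
\[
(\phi_{wl},|x|\phi_{wl})=o(t^{1/2}).
\]
No better rate is true, even for smooth compactly supported potentials.

\begin{thm}\label{T3}
Let $d=3$, $f=0$, $\eta>0$, and let $\omega(t)>0$ tend to zero as $t\to\infty$. There are a real radial potential $V(t,x)$, supported in $|x|\leq1$ and bounded with all its derivatives, and a radial Schwartz function $\phi_0$ with $\|\phi_0\|_2=1$, such that (H1) holds and
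\[
\limsup_{t\to\infty}\|\phi(t)-e^{it\Delta}\phi_+\|_{L^2(|x|>\omega(t)\sqrt t)}\geq1-\eta .
\]
\end{thm}

We now compare these results with earlier work.

The soliton resolution conjecture predicts that a generic bounded solution splits into radiation and coherent structures in uniform motion. Tao \cite{Tao04} split radial solutions of the cubic equation in $\R^3$ into radiation and a weakly bound part. He asked there whether, without symmetry, the speeds of the concentration points stabilize. For $d\geq5$ he obtained an attractor that is compact modulo finitely many translations \cite{Tao07}.

Our starting point is the theorem of Liu and Soffer \cite{LS}. They treat radial solutions in $\R^3$ with weighted data, when the whole interaction is $O(t^{-\beta_0})$ on $|x|\geq t^{\alpha_0}$, with $\beta_0>1$ and $\alpha_0<1$. They obtain a free wave and one weakly localized part, with $(\phi_{wl},|x|\phi_{wl})\lesssim t^{1/2}$. Their proof of this last bound uses the decay for every $\alpha_0\in(\frac13,1)$. If we regard their interaction as $V$, then decay for one $\alpha_0<1$ gives (H3), and decay for one $\alpha_0<\frac12$ gives \eqref{Valpha} with $\alpha=\frac12$, $s=0$. Case (ii) of Theorem \ref{T2} reaches every power $p\in(\frac43,4)$.

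Soffer and Wu \cite{SW} constructed the free channel for general data. They proved localization in $|x|\leq t^{1/2+\epsilon}$ for interactions that are $O(\jx^{-\sigma})$ with $\sigma>2$. They also treated charge transfer potentials, whose velocities are prescribed. Soffer and Stewart \cite{SSt1,SSt2} studied dimension one, with the same radius for the mass and better localization for the kinetic energy. For radial solutions in $d\geq5$, uniform localization is known under suitable hypotheses \cite{Tao07,SW2}. Theorem \ref{T3} rules this out in $d=3$. The spreading mechanism in that theorem, an eigenvalue drifting slowly to the threshold, is due to Yafaev \cite{Y1,Y2}. Spreading solutions for potentials that themselves spread were constructed in \cite{SW3}.

Hassell, Jia and Wu \cite{HJW} formulated the \emph{weak soliton resolution conjecture} for a class of nonlinearities in $\R^3$ for which (H1) and (H2) hold. It asserts that a solution scatters in $L^2$ outside arbitrarily thin cones around finitely many rays. They proved scattering in the complement of finitely many thin cones, assuming that the solution is small in $L^\infty$ on a slightly larger set. The existence of such cones was left open. As reported there, Jia \cite{Jia} had settled the case of the $\dot H^{1/2}$-critical power in $d\geq5$, using Tao's attractor. Theorem \ref{T1} proves the conjecture, for $H^1$ data and in every dimension.

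Two recent results on mass-critical blow-up are related to ours through the pseudoconformal symmetry of the single nonlinearity $-|\phi|^{4/d}\phi$. Zhang \cite{Zh} proved that the solution converges at the blow-up time away from finitely many points. Kwak and Kwon \cite{KK} proved convergence outside $|x|\leq\epsilon\sqrt{T-t}$ in the radial case. Zhang's proof, like ours, uses virial weights that degenerate near the concentration points, an extremal choice of sequence, and absorption on nested regions. It controls the virial inside the concentration regions by the energy identity of the mass-critical equation, which is not available for \eqref{eq}.

We use propagation observables \cite{SS}, of the convex type introduced by Graf \cite{Graf} and used by Derezi\'nski \cite{Der} to construct asymptotic velocities for $N$-body systems. For a convex function $g$ of $y=x/t$, the associated observable is almost increasing as long as $g$ is affine wherever the mass concentrates. The difficulty is that these places are unknown and might wander. We first flatten $g$ on balls of radius $\delta$, over relative times of order $\delta$. This shows that, in any scaling limit, $t$ times the mean of $g$ is a convex function of $t$. An extremal scaling limit is therefore stationary. A second comparison at order $\delta^2$ shows that the concentration points never leave the atoms of this limit. Theorem \ref{T2} rests on a different fact: a bounded free wave in a half-space, with no initial data and no outgoing radiation, vanishes.

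\begin{rem}
Theorem \ref{T1} gives convergence in $H^s$ only for $s<1$. We reach $H^1$ in Theorem \ref{T2}, under an assumption on one derivative of the interaction. The main theorem of \cite{LS} also has statements on the smoothness of $\phi_{wl}$ and on periodic solutions, which we do not address.
\end{rem}

\section{Notations and Preliminaries}

\subsection{Notations}
Throughout Sections 2--5 we assume (H1)--(H3). A constant is \emph{structural} if it depends only on $d,p_1,p_2,C_f,E$. The mass $M=\|\phi(t)\|_2^2$ is conserved. We put
\[
\bp=-i\nabla,\qquad J=2\bp-\frac xt,\qquad \D F(t)=-i\int_0^te^{i(t-s)\Delta}F(s)\,ds,\qquad I_k=[2^k,2^{k+1})\quad(k\geq0).
\]
All cutoff functions are smooth and take values in $[0,1]$. The cutoff $\chi_0$ equals $1$ on $B(0,\frac12)$ and is supported in $B(0,1)$. We say that $u(t)$ \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $L^2$.

\subsection{Strichartz estimates}
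Call $(q,r)$ admissible if $\frac2q+\frac dr=\frac d2$, $2<q\leq\infty$ and $r<\infty$. For admissible pairs, the Strichartz estimates \cite{Caz,KT} read
\[
\|e^{it\Delta}u\|_{L^qL^r}\lesssim\|u\|_2,\qquad \|\D F\|_{L^qL^r}\lesssim\|F\|_{L^{\tilde q'}L^{\tilde r'}}.
\]
Let $r_i=p_i+2$ and $q_i=4r_i/(dp_i)$. These pairs are admissible, $q_i\leq r_i$, and $\|\phi(t)\|_{r_i}\lesssim E$. Set
\[
S=L^{q_1}L^{r_1}\cap L^{q_2}L^{r_2},\qquad N=L^{q_1'}L^{r_1'}+L^{q_2'}L^{r_2'},\qquad\theta=\min_i q_i-2>0.
\]
We write $S(Z)$, $N(Z)$ for the norms restricted to a spacetime set $Z$. By H\"older's inequality,
\[
\||\phi|^{p_i}u\|_{L^{q_i'}L^{r_i'}}\leq\|\phi\|_{L^\infty L^{r_i}}^{r_i-q_i}\|\phi\|_{L^{q_i}L^{r_i}}^{q_i-2}\|u\|_{L^{q_i}L^{r_i}}.
\]
Thus, with a structural constant,
\begin{equation}\label{NL}
\|f(t,|\phi|)u\|_{N(Z)}\lesssim\|\phi\|_{S(Z)}^\theta\|u\|_{S(Z)}\qquad\text{if }\|\phi\|_{S(Z)}\leq1 .
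\end{equation}
Let $\|u\|_{\ell^2S}^2=\sum_k\|u\|^2_{S(I_k\times\R^d)}$, and define $\ell^2N$ in the same way.

\begin{lem}\label{dyadic}
We have $\|e^{it\Delta}u\|_{\ell^2S}\lesssim\|u\|_2$. If $F\in\ell^2N$ is supported in $t\geq1$, then $\|\D F\|_{\ell^2S}\lesssim\|F\|_{\ell^2N}$ and $\D F$ scatters. The same is true with $L^1L^2$ in place of $\ell^2N$.
\end{lem}

\begin{proof}
Let $T_{kl}F=1_{I_k}(t)\int_{I_l}e^{i(t-s)\Delta}F(s)\,ds$. This operator maps $L^{q_i'}L^{r_i'}$ to each admissible space, uniformly in $k,l$. For $|k-l|\geq2$, the dispersive bound $\|e^{it\Delta}\|_{r_i'\to r_i}\lesssim|t|^{-2/q_i}$ shows that its norm into $L^{q_i}L^{r_i}$ is $O(2^{-|k-l|/q_i})$. Both pairs $(q_j,r_j)$ are interior to the admissible range. Interpolation therefore gives $\|T_{kl}\|_{N\to S}\lesssim2^{-c|k-l|}$ with $c>0$.

Schur's test, with the retarded estimate for $k=l$, gives the bound on $\D F$. Schur's test and $TT^*$ give the homogeneous bound. The dual of the latter shows that $\int^\infty e^{-is\Delta}F\,ds$ converges. The case of $L^1L^2$ follows by Minkowski's inequality.
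\end{proof}

\subsection{Phase space operators}
For $\chi\in C_c^\infty(\R^d)$ put $[\chi]=\int|\hat\chi(\xi)|\langle\xi\rangle^2d\xi$. Direct computation gives
\begin{equation}\label{Jid}
Je^{it\Delta}=-t^{-1}e^{it\Delta}x,\qquad e^{2i\xi\cdot\bp}=e^{i|\xi|^2/t}\,e^{i\xi\cdot x/t}\,e^{i\xi\cdot J}.
\end{equation}
In particular the operators $e^{i\xi\cdot J}$ are isometries of $L^r$, and so $\|(e^{i\xi\cdot J}-1)u\|_r\leq|\xi|\|Ju\|_r$. Fourier inversion now gives, for $2\leq r<\infty$ and $t,R>0$,
\begin{align}
\|(\chi(2\bp)-\chi(x/t))u\|_r&\lesssim[\chi]\big(\|(2\bp-x/t)u\|_r+t^{-1}\|u\|_r\big),\label{ps1}\\
\|e^{it\Delta}\chi_0(x/R)u\|_r&\lesssim\|e^{it\Delta}u\|_r.\label{ps2}
\end{align}
By \eqref{Jid}, \eqref{ps1} and density,
\begin{equation}\label{ps3}
e^{-it\Delta}\chi(x/t)e^{it\Delta}\to\chi(2\bp)\quad\text{strongly on }L^2 .
\end{equation}

\subsection{The distribution of velocities}
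For $t\geq1$ define a measure of mass $M$ by $\mu_t(h)=\int h(x/t)|\phi(t,x)|^2dx$. The continuity equation gives
\begin{equation}\label{mudot}
\frac d{dt}\mu_t(h)=\frac1t\int\nabla h(x/t)\cdot\re(\bar\phi J\phi)\,dx,\qquad\Big|\frac d{dt}\mu_t(h)\Big|\lesssim\frac{\|\jy\nabla h\|_\infty}t .
\end{equation}
It also gives $|\frac d{dt}\int\chi_0(x/R)|\phi|^2|\lesssim R^{-1}$. Integrating over $[0,t]$ with $R=Yt$, we find
\[
\mu_t(|y|\geq Y)\leq\|\phi_0\|^2_{L^2(|x|>Y/2)}+C/Y.
\]
So the family $(\mu_t)_{t\geq1}$ is tight. Weak convergence of these measures, or of their limits, may therefore be tested on a dense subset of $C_0(\R^d)$.

\section{Propagation Estimates}

\subsection{Regions of small mass}
Given $x_0,y\in\R^d$ and $I=[t_1,t_2]$, let $B_R(t)=B(x_0+ty,R)$ and $Z_R=\{(t,x):t\in I,\ x\in B_R(t)\}$.

\begin{lem}\label{epsreg}
There are structural constants $\eta_0\in(0,1)$ and $C_1$ with the following property. Suppose that $R\geq1$ and
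\begin{equation}\label{small}
\eta:=\sup_{t\in I}\|\phi\|_{L^2(B_{4R}(t))}+\int_I\Big(\frac1{R^2}+\Big\|\frac{|(2\bp-y)\phi|}R+|V\phi|\Big\|_{L^2(B_{4R}(t))}\Big)dt\leq\eta_0 .
\end{equation}
Then $\|\phi\|_{S(Z_R)}\leq C_1b\leq C_1\eta\leq1$, where
\[
b=\|\phi(t_1)\|_{L^2(B_{2R}(t_1))}+\int_I\Big\|\frac{|(2\bp-y)\phi|}R+\frac{|\phi|}{R^2}+|V\phi|\Big\|_{L^2(B_{2R}(t))}dt .
\]
\end{lem}

\begin{proof}
Clearly $b\leq\eta$. For $\chi=\chi_0((x-x_0-ty)/2R)$ we have
\[
(i\partial_t+\Delta)(\chi\phi)=f\chi\phi+\chi V\phi+i\nabla\chi\cdot(2\bp-y)\phi+(\Delta\chi)\phi .
\]
The norm $\|\chi\phi\|_{S(Z_{2R})}$ is finite by (H1). By the Strichartz estimates and \eqref{NL}, there are structural $c_1,C_1>0$ such that
\begin{equation}\label{absorb}
\|\phi\|_{S(Z_{2R})}\leq c_1\quad\Longrightarrow\quad\|\chi\phi\|_{S(Z_{2R})}\leq C_1b .
\end{equation}
We verify the left side for $R\in[2^n,2^{n+1})$ by induction on $n$. If $n=0$, then $|I|\leq4\eta_0$. The bound then follows from $\|\phi(t)\|_{r_i}\lesssim E$, if $\eta_0$ is small.

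If $n\geq1$, cover $B(x_0,2R)$ by $C_d$ balls of radius $R/2$ centered in it. Divide $I$ into four intervals, each carrying a quarter of the integral in \eqref{small}. On passing to one of these balls and replacing $R$ by $R/2$, the integrand grows by a factor of at most four. So each of the $4C_d$ smaller cylinders satisfies \eqref{small}. By induction $\|\phi\|_{S(Z_{2R})}\leq4C_dC_1\eta_0$, which is at most $c_1$ if $\eta_0$ is small.
\end{proof}

We set $m_*=(\eta_1/11)^2$, where $\eta_1\leq\eta_0$ is a structural constant to be fixed in the proof of Proposition \ref{local}. Let $\Sigma\subset\R^d$ be a finite set containing $0$, and let $0<\delta<1$. We say that $Q_\delta$ holds at time $t$ if
\[
\mu_t(B(y,\delta/2))\leq4m_*\qquad\text{whenever }\dist(y,\Sigma)\geq\delta .
\]

\begin{lem}\label{pressure}
There are $T_*$ and $C$, depending on $\phi,\Sigma,\delta$, such that if $T_*\leq T_1\leq T_2$ and $Q_\delta$ holds on $[T_1,T_2]$, then
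\[
\int_{T_1}^{T_2}\int_{\dist(x/t,\Sigma)\geq2\delta}(|\phi|^{r_1}+|\phi|^{r_2})\,dx\,\frac{dt}t\leq\frac C{T_1}.
\]
\end{lem}

\begin{proof}
Let $I=[T,T']\subset[T_1,T_2]$ with $T'\leq(1+c)T$, and put $R=\delta T/8$. Cover $\R^d$ by balls $B(x_l,R)$ whose doubles have bounded overlap. Keep those that meet $\{x:\dist(x/t,\Sigma)\geq2\delta\}$ for some $t\in I$. If $c=c(\Sigma,\delta,E)$ is small, their centers satisfy $\dist(x_l/t,\Sigma)\geq\delta$ for all $t\in I$. Hence $B(x_l,4R)$ carries mass at most $4m_*$ and lies in $|x|\geq\delta t/2$.

With $y=0$, the quantity \eqref{small} is at most $2\sqrt{m_*}+16cE/\delta+o(1)$ as $T\to\infty$, by (H3). So Lemma \ref{epsreg} applies when $c$ is small and $T_*$ is large. The corresponding numbers $b_l$ satisfy $\sum b_l^2\leq C$, by bounded overlap and Minkowski's inequality. Since $2<q_i\leq r_i$,
\[
\sum_l\int_I\int_{B(x_l,R)}|\phi|^{r_i}\lesssim\sum_l\|\phi\|_{S(I\times B(x_l,R))}^{q_i}\lesssim\sum_lb_l^2\leq C .
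\]
Divide by $T$ and sum over $T=(1+c)^jT_1$.
\end{proof}

\subsection{The propagation observable}
Let $\G$ be the set of functions $g=\jy+h$, where $h\in C_c^\infty(\R^d)$ is real and $\nabla h(0)=0$. For $g\in\G$, or for real $g\in C_c^\infty$, define
\[
\Phi_g(t)=\int(g-y\cdot\nabla g)|\phi|^2+2\nabla g\cdot\im(\bar\phi\nabla\phi)\,dx,\qquad D_g(t)=\int\overline{J\phi}\cdot(\nabla^2g)J\phi\,dx .
\]
Here functions of $y$ are evaluated at $y=x/t$. Both quantities are bounded in $t$, because $g-y\cdot\nabla g$, $\nabla g$, $\nabla^2g$, $(\nabla^2g)y$ and $y\cdot(\nabla^2g)y$ are bounded. By \eqref{mudot}, $\Phi_h=\frac d{dt}(t\mu_t(h))$ for $h\in C_c^\infty$. For $g=\jy+h\in\G$ we put
\begin{equation}\label{Ag}
A_g(t)=\int_1^t\Phi_{\jy}(s)\,ds+t\mu_t(h),\qquad\text{so that}\quad A_g'=\Phi_g .
\end{equation}
This replaces $t\mu_t(g)$, which may be infinite for data without decay.

Call $g$ \emph{$\delta$-flat} if $\nabla g(0)=0$ and $\nabla^2g(y)=0$ whenever $\dist(y,\Sigma)<2\delta$.

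\begin{prop}\label{mono}
Let $g$ be $\delta$-flat. There is a function $\varepsilon(T)$, tending to zero as $T\to\infty$, such that whenever $T_*\leq T_1\leq T_2$ and $Q_\delta$ holds on $[T_1,T_2]$,
\[
\Big|\Phi_g(T_2)-\Phi_g(T_1)-\int_{T_1}^{T_2}D_g(t)\,\frac{dt}t\Big|\leq\varepsilon(T_1).
\]
\end{prop}

\begin{proof}
Let $F$ be the right side of \eqref{eq}. The virial identity for the weight $tg(x/t)$ is
\[
\Phi_g'=\frac{D_g}t-\frac1{t^3}\int\Delta^2g\,|\phi|^2dx+\re\int\bar F\Big(4\nabla g\cdot\nabla\phi+\frac2t\Delta g\,\phi\Big)dx .
\]
It is justified by mollifying in $x$, since $\phi\in C_tH^1$, $F\in L^1_{loc}L^2$, and all the coefficients are bounded. The second term is $O(t^{-3})$. As $g$ is constant on $B(0,2\delta)$, the contribution of $V\phi$ is $O(\|V\phi\|_{L^2(|x|\geq2\delta t)})$, which is integrable by (H3).

Finally, $\re(f\bar\phi\nabla\phi)=\nabla\mathcal F$, where $\mathcal F=\int_0^{|\phi|}f(t,u)u\,du$. So $f\phi$ contributes
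\[
\frac1t\int\Delta g\,(2f|\phi|^2-4\mathcal F)\,dx .
\]
The time integral of this term is $O(1/T_1)$ by Lemma \ref{pressure}.
\end{proof}

\section{The velocity limit}

For a finite measure $\nu$ on $\R^d$, define the finite set
\[
\Sigma(\nu)=\{0\}\cup\{y:\nu(\{y\})\geq m_*\}.
\]
This section proves the following result.

\begin{thm}\label{velocity}
As $t\to\infty$, $\mu_t$ converges weakly to a measure $\nu$. With $\Sigma=\Sigma(\nu)$:
\begin{enumerate}
\item For every sufficiently small $\delta$, the condition $Q_\delta$ holds for all large $t$.
\item For every compact $K\subset\R^d\setminus\Sigma$,
\begin{equation}\label{PE}
\int_1^\infty\|J\phi\|^2_{L^2(x/t\in K)}\,\frac{dt}t<\infty .
\end{equation}
\end{enumerate}
\end{thm}

Fix $Y$ such that $\mu_t(|y|\geq Y)\leq m_*$ for all $t\geq1$.

\subsection{Flattening a convex function}
Let $g\in\G$ have positive definite Hessian everywhere, and let $\Sigma\ni0$ be finite. For $z\in\Sigma$, let $\ell_z$ be the affine function tangent to $g$ at $z$, and let $s_z=g-\ell_z$. There are $c,\Lambda>0$ such that
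\[
c\min(|y-z|,|y-z|^2)\leq s_z(y)\leq\Lambda|y-z|^2 .
\]
Choose a smooth convex nonincreasing function $\Theta$ with $\Theta(s)=2-s$ for $s\leq1$ and $\Theta(s)=0$ for $s\geq3$. Put
\[
\epsilon_\delta=4\Lambda\delta^2,\qquad\zeta_\delta=\sum_{z\in\Sigma}\Theta(s_z/\epsilon_\delta),\qquad g^\delta=g+\epsilon_\delta\zeta_\delta .
\]
For small $\delta$ the summands are supported in disjoint balls $B(z,C\delta)$. With $c_2>0$ independent of $\delta$, we have
\begin{equation}\label{zeta}
0\leq\zeta_\delta\leq2,\qquad\zeta_\delta=2\text{ on }\Sigma,\qquad\zeta_\delta(y)\leq2-c_2\ \text{ if }\dist(y,\Sigma)\geq\delta/2 .
\end{equation}
On $B(z,C\delta)$ we have $g^\delta=\ell_z+\epsilon_\delta\Psi(s_z/\epsilon_\delta)$, where $\Psi(s)=s+\Theta(s)$. The function $\Psi$ is convex, nondecreasing, and constant for $s\leq1$. Therefore \emph{$g^\delta$ belongs to $\G$, is convex, and is $\delta$-flat.}

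\begin{lem}\label{persist}
Suppose $t_n\to\infty$ and $\mu_{t_n}\wto\nu$, and let $\Sigma=\Sigma(\nu)$. There are $c>0$ and $\delta_0=\delta_0(\nu)>0$ with the following property. For each $\delta<\delta_0$ and all large $n$, the condition $Q_\delta$ holds whenever $|t/t_n-1|\leq c\delta$.
\end{lem}

\begin{proof}
The atoms of $\nu$ outside $\Sigma$ have mass less than $m_*$. By compactness, for small $\delta$ we have $\nu(B(y,3\delta/4))\leq2m_*$ whenever $\dist(y,\Sigma)\geq\delta$. For such $y$ with $|y|\leq Y+1$, take a cutoff $h_y$ equal to $1$ on $B(y,\delta/2)$ and supported in $B(y,3\delta/4)$, with $|\nabla h_y|\lesssim1/\delta$. These cutoffs are equicontinuous, so $\mu_{t_n}(h_y)\leq3m_*$ for large $n$, uniformly in $y$. By \eqref{mudot},
\[
|\mu_t(h_y)-\mu_{t_n}(h_y)|\leq C_Y\delta^{-1}|\log(t/t_n)|\leq m_*
\]
if $c$ is small. For $|y|>Y+1$ we use the choice of $Y$.
\end{proof}

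\subsection{Scaling limits}
Let $\lambda_n\to\infty$. By \eqref{mudot}, tightness and the Arzel\`a--Ascoli theorem, along a subsequence
\[
\mu_{\lambda_nt}\wto\nu_t,\qquad\lambda_n^{-1}A_{\jy}(\lambda_nt)\to B(t),
\]
locally uniformly in $t>0$. The family $\nu_t$ is weakly continuous. For $g=\jy+h\in\G$, the functions $\lambda_n^{-1}A_g(\lambda_nt)$ then converge to $B_g(t)=B(t)+t\nu_t(h)$.

\begin{lem}\label{convex}
If $g\in\G$ has positive definite Hessian everywhere, then $B_g$ is convex on $(0,\infty)$.
\end{lem}

\begin{proof}
Fix $t_0>0$ and flatten $g$ around $\Sigma=\Sigma(\nu_{t_0})$. Let $\tau=c\delta t_0$, with $c$ from Lemma \ref{persist}. By that lemma and Proposition \ref{mono}, the function $t\mapsto\Phi_{g^\delta}(\lambda_nt)$ is nondecreasing on $[t_0-\tau,t_0+\tau]$, up to an error that vanishes as $n\to\infty$. Hence $B_{g^\delta}$ is convex on this interval. This gives
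\begin{multline*}
B_g(t_0+\tau)+B_g(t_0-\tau)-2B_g(t_0)\\
\geq\epsilon_\delta\big[2t_0\nu_{t_0}(\zeta_\delta)-(t_0+\tau)\nu_{t_0+\tau}(\zeta_\delta)-(t_0-\tau)\nu_{t_0-\tau}(\zeta_\delta)\big].
\end{multline*}
By \eqref{zeta}, $\nu_{t_0}(\zeta_\delta)\geq2\nu_{t_0}(\Sigma)$. The support of $\zeta_\delta$ shrinks to $\Sigma$, so weak continuity gives $\limsup_{\delta\to0}\nu_{t_0\pm\tau}(\zeta_\delta)\leq2\nu_{t_0}(\Sigma)$. Since $\epsilon_\delta/\tau^2$ does not depend on $\delta$, we obtain
\[
\liminf_{\tau\to0}\frac{B_g(t_0+\tau)+B_g(t_0-\tau)-2B_g(t_0)}{\tau^2}\geq0 .
\]
This holds at every $t_0$. So for any $\sigma>0$ and any affine $\ell$, the continuous function $B_g+\sigma t^2-\ell$ has no local maximum. Thus $B_g+\sigma t^2$ is convex, and we let $\sigma\to0$.
\end{proof}

\begin{lem}\label{stationary}
Let $a^*=\limsup_{t\to\infty}A_{\jy}(t)/t$, which is finite. There are a sequence $\lambda_n\to\infty$ and a measure $\nu$ such that $B(t)=a^*t$ and $\nu_t=\nu$ for all $t>0$.
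\end{lem}

\begin{proof}
Choose $\lambda_n$ realizing the upper limit, and pass to a subsequence as above. The function $B(t)-a^*t$ is convex and nonpositive on $(0,\infty)$, and it vanishes at $t=1$. Hence it vanishes identically.

Let $h\in C_c^\infty$ be real with $\nabla h(0)=0$. For small $\sigma>0$, Lemma \ref{convex} applies to both $\jy+\sigma h$ and $\jy-\sigma h$. So $t\nu_t(h)$ is affine in $t$. It tends to zero as $t\to0$, and therefore $\nu_t(h)$ is constant. Such $h$ are dense in $C_0$.
\end{proof}

\subsection{Proof of Theorem \ref{velocity}}
Take $\lambda_n$ and $\nu$ from Lemma \ref{stationary}, and let $\Sigma=\Sigma(\nu)$. Let $\zeta_\delta$ and $\epsilon_\delta$ come from flattening $\jy$ around $\Sigma$. Suppose that (1) fails. Then there is a sequence of values $\delta\to0$ for each of which $Q_\delta$ fails at arbitrarily large times.

\textbf{Step 1: The exit time.} Fix such a $\delta<\delta_0(\nu)$. For any $t_n\in[\lambda_n,2\lambda_n]$ we have $\mu_{t_n}\wto\nu$. By Lemma \ref{persist}, $Q_\delta$ therefore holds on $[\lambda_n,2\lambda_n]$ for large $n$. Let $T_n\in[2\lambda_n,\infty)$ be the largest time such that $Q_\delta$ holds on $[\lambda_n,T_n]$.

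Since $t\mapsto\mu_t$ is continuous in total variation, there are points $z_n$ with $\dist(z_n,\Sigma)\geq\delta$ and $\mu_{T_n}(B(z_n,\delta/2))\geq3m_*$. They satisfy $|z_n|\leq Y+1$. Along a subsequence, $z_n\to z^\delta$ and $\mu_{T_n}\wto\nu^\delta$, where
\begin{equation}\label{exit}
\dist(z^\delta,\Sigma)\geq\delta,\qquad\nu^\delta\big(\overline B(z^\delta,\delta/2)\big)\geq3m_* .
\end{equation}

\textbf{Step 2: Comparison of $\nu^\delta$ with $\nu$.} Let $g=\jy+h\in\G$ be convex and $\delta$-flat, and put $a=a^*+\nu(h)$. We have $B_g(t)=at$. Hence the mean of $\Phi_g$ over $[\lambda_n,2\lambda_n]$ tends to $a$, and so does $A_g(2\lambda_n)/2\lambda_n$. Proposition \ref{mono} then gives $\Phi_g\geq a-o(1)$, uniformly on $[2\lambda_n,T_n]$. Integrating, we find $\liminf A_g(T_n)/T_n\geq a$.

On the other hand, \eqref{Ag} and the definition of $a^*$ give $\limsup A_g(T_n)/T_n\leq a^*+\nu^\delta(h)$. We conclude that
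\begin{equation}\label{order}
\nu^\delta(h)\geq\nu(h).
\end{equation}

\textbf{Step 3: The limit $\delta\to0$.} Let $h\in C_c^\infty$ be real and locally constant near $\Sigma$. Choose $\sigma>0$ so that $\jy\pm\sigma h$ are convex. For small $\delta$, the two functions $\jy+\epsilon_\delta\zeta_\delta\pm\sigma h$ are convex and $\delta$-flat. By \eqref{order},
\begin{equation}\label{two}
\sigma|\nu^\delta(h)-\nu(h)|\leq\epsilon_\delta\big(\nu^\delta(\zeta_\delta)-\nu(\zeta_\delta)\big)\leq2M\epsilon_\delta .
\end{equation}
Such $h$ are dense in $C_0$, so $\nu^\delta\wto\nu$ as $\delta\to0$. Along a subsequence $z^\delta\to z$. By \eqref{exit}, $\nu(\{z\})\geq3m_*$, so $z\in\Sigma$.

Let $K$ be a compact neighborhood of $\Sigma$. For small $\delta$ it contains both $\supp\zeta_\delta$ and the ball in \eqref{exit}. The middle term of \eqref{two} is nonnegative, so \eqref{zeta} and \eqref{exit} give
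\[
2\nu(\Sigma)\leq\nu(\zeta_\delta)\leq\nu^\delta(\zeta_\delta)\leq2\nu^\delta(K)-3c_2m_* .
\]
Let $\delta\to0$ and then shrink $K$ to $\Sigma$. We get $0\leq-3c_2m_*$, a contradiction. This proves (1).

\textbf{Step 4: Conclusion.} Given a compact $K\subset\R^d\setminus\Sigma$, take $\delta$ so small that $\zeta_\delta=0$ near $K$. The convex function $g=\jy+\epsilon_\delta\zeta_\delta$ has Hessian bounded below by a positive constant on $K$. Since $\Phi_g$ is bounded, (1) and Proposition \ref{mono} give \eqref{PE}.

Let $h\in C_c^\infty$ be real and locally constant near $\Sigma$. By \eqref{PE} and Proposition \ref{mono}, $\Phi_h(t)$ converges. Since $\Phi_h=(t\mu_t(h))'$, so does $\mu_t(h)$. Its limit along $\lambda_n$ is $\nu(h)$, and hence $\mu_t\wto\nu$. \qed

\section{Wave operator}

We keep the measure $\nu$ and the set $\Sigma$ of Theorem \ref{velocity}. Cutting $\phi$ off to a cone creates a source on the boundary of the cone. By \eqref{PE}, its $L^1L^2$ norms on dyadic intervals are square summable, but they need not be summable. The next lemma shows that this is enough away from the boundary.

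\subsection{Sources supported in another cone}

\begin{lem}\label{source}
Let $K$ be a compact subset of a ball $B$, and let $\chi\in C_c^\infty(B)$ be real and vanish on $K$. Let $G$ be supported in $\{t\geq1,\ x/t\in K\}$, and suppose that $\gamma_k=\|G\|_{L^1(I_k;L^2)}$ is square summable. Then $\chi(x/t)\D G$ scatters, and
\[
\|\chi(x/t)\D G\|_{\ell^2S}\leq C_B[\chi]\,\|\gamma\|_{\ell^2}.
\]
\end{lem}

\begin{proof}
In this proof the implicit constants are $C_B[\chi]$.

\textbf{Step 1: Replacing $\chi(x/t)$ by $\chi(2\bp)$.} Let $s\in I_l$ and $t\in I_k$, with $k\geq l+2$. Put $\tau=t-s$ and $\psi=e^{i\tau\Delta}G(s)$. Then $|\chi(x/t)-\chi(x/\tau)|\lesssim s/t$. Also $(2\bp-x/\tau)\psi=-\tau^{-1}e^{i\tau\Delta}xG(s)$, and $|x|\leq C_Bs$ on the support of $G(s)$. By \eqref{ps1} and the Strichartz estimates, $(\chi(x/t)-\chi(2\bp))\psi$ has norm $\lesssim2^{l-k}\|G(s)\|_2$ in $S\cap L^\infty L^2$ over $I_k$. The same bound holds for $k=l,l+1$, since both cutoffs are bounded on $L^r$. Integrating in $s$,
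\[
\|(\chi(x/t)-\chi(2\bp))\D G\|_{(S\cap L^\infty L^2)(I_k\times\R^d)}\lesssim\sum_{l\leq k}2^{l-k}\gamma_l .
\]
The right side is square summable in $k$. It remains to treat $\chi(2\bp)\D G$.

\textbf{Step 2: Almost orthogonality.} Let $u_l=\int_{I_l}e^{-is\Delta}\chi(2\bp)G(s)\,ds$. We claim that
\begin{equation}\label{shell}
\|\jx u_l\|_2\lesssim2^l\gamma_l,\qquad\|\jx^{-1}u_l\|_2\lesssim2^{-l}\gamma_l .
\end{equation}
The first bound follows from $xe^{-is\Delta}=e^{-is\Delta}(x-2s\bp)$ and the supports of $\chi$ and $G$. For the second, note that $\chi(x/s)G(s)=0$. By \eqref{Jid} and \eqref{ps1}, for Schwartz $\psi$,
\[
|(\psi,e^{-is\Delta}\chi(2\bp)G(s))|=|((\chi(2\bp)-\chi(x/s))e^{is\Delta}\psi,G(s))|\lesssim s^{-1}\|\jx\psi\|_2\|G(s)\|_2 .
\]
This proves \eqref{shell}, which in turn gives $|(u_k,u_l)|\leq C_B[\chi]^22^{-|k-l|}\gamma_k\gamma_l$. So $u=\sum u_l$ converges in $L^2$, and $\|u\|_2\lesssim\|\gamma\|_{\ell^2}$.

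On $I_k$, the function $\chi(2\bp)\D G$ equals $-ie^{it\Delta}\sum_{l<k}u_l$, up to a term of norm $\lesssim\gamma_k$ in $S\cap L^\infty L^2$. In particular it scatters. By \eqref{shell} again,
\[
\Big\|\sum_{l<k}u_l-\chi_0(2^{-k}x)u\Big\|_2\lesssim\sum_l2^{-|k-l|}\gamma_l .
\]
Finally, \eqref{ps2} gives $\|e^{it\Delta}\chi_0(2^{-k}x)u\|_{S(I_k\times\R^d)}\leq C\|e^{it\Delta}u\|_{S(I_k\times\R^d)}$. We take the $\ell^2$ norm in $k$ and apply Lemma \ref{dyadic}.
\end{proof}

\subsection{The free channel}

\begin{prop}\label{local}
For every real $\chi\in C_c^\infty(\R^d\setminus\Sigma)$, the limit $\phi_\chi=\lim_{t\to\infty}e^{-it\Delta}\chi(x/t)\phi(t)$ exists in $L^2$.
\end{prop}

\begin{proof}
By a partition of unity it suffices to treat $\chi$ supported near a given point $z\notin\Sigma$. Choose $\delta\leq\dist(z,\Sigma)$ such that $Q_\delta$ holds for all large $t$. By \eqref{PE}, the numbers
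\[
e_k=\Big(\int_{I_k}\|J\phi\|^2_{L^2(|x/t-z|\leq\delta/2)}\frac{dt}t\Big)^{1/2}
\]
are square summable. Let $\rho=\delta/16$ and $\Gamma_{a,k}=\{(t,x):t\in I_k,\ |x/t-z|<a\}$.

\textbf{Step 1: Smallness on each dyadic interval.} Apply Lemma \ref{epsreg} on $\overline{I_k}$, with $x_0=0$, $y=z$ and $R=2^k\delta/8$. On $B_{4R}(t)$ the mass is at most $4m_*$, and $|(2\bp-z)\phi|\leq|J\phi|+\frac\delta2|\phi|$. So the quantity \eqref{small} is at most $10\sqrt{m_*}+o(1)$ as $k\to\infty$. Hence there is a $k_0$ such that
\begin{equation}\label{blocks}
\|\phi\|_{S(\Gamma_{\rho,k})}\leq C_1\eta_1\qquad(k\geq k_0).
\end{equation}

\textbf{Step 2: Square summability.} Fix $k_1>k_0$ and put $X(a)^2=\sum_{k=k_0}^{k_1}\|\phi\|^2_{S(\Gamma_{a,k})}$. Let $\rho/4\leq a<a'\leq\rho$ and $\kappa=a'-a$. Choose a cutoff $\tilde\chi$ equal to $1$ on $B(z,a+\kappa/2)$ and supported in $B(z,a')$. Choose a cutoff $\chi$ equal to $1$ on $B(z,a)$ and supported in $B(z,a+\kappa/2)$. We may assume that their derivatives of order $j$ are $O(\kappa^{-j})$.

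Let $T=2^{k_0}$, and evaluate the cutoffs at $x/t$. For $t\geq T$, with all sources restricted to $t\geq T$,
\begin{equation}\label{duh}
\tilde\chi\phi=e^{i(t-T)\Delta}(\tilde\chi\phi)(T)+\D(\tilde\chi V\phi)+\D(\tilde\chi f\phi)+\D G,\qquad G=\frac it\nabla\tilde\chi\cdot J\phi+\frac{\Delta\tilde\chi}{t^2}\phi .
\end{equation}
Here $\|G\|_{L^1(I_k;L^2)}\lesssim\kappa^{-2}(e_k+2^{-k})$, and $\chi$ vanishes on $\supp\nabla\tilde\chi$. Multiply \eqref{duh} by $\chi$ and restrict to $t<2^{k_1+1}$. Estimate the last term by Lemma \ref{source}. Estimate the others by Lemma \ref{dyadic}, using (H3), \eqref{NL} and \eqref{blocks}. The result is
\[
X(a)\leq C(a'-a)^{-A}+C_2\eta_1^\theta X(a').
\]
Here $A>0$ depends only on $d$, and $C$ is independent of $a,a',k_1$. The constant $C_2$ is structural, because for the nonlinear term we used only $0\leq\chi,\tilde\chi\leq1$. We now fix $\eta_1$ so that $C_2\eta_1^\theta\leq\frac12$.

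We iterate as in \cite{GG}, with $a_j=\rho(1-\sigma^j/2)$ and $\sigma^A=\frac34$. This gives
\[
X(\rho/2)\leq C'\sum_{i<j}(2/3)^i+2^{-j}X(\rho).
\]
Since $X(\rho)$ is finite, we may let $j\to\infty$ and then $k_1\to\infty$. Thus $\sum_{k\geq k_0}\|\phi\|^2_{S(\Gamma_{\rho/2,k})}<\infty$.

\textbf{Step 3: Convergence.} Take $a=\rho/4$ and $a'=\rho/2$ in \eqref{duh}. By Step 2 and \eqref{NL}, $\tilde\chi f\phi\in\ell^2N$. So the first three terms on the right scatter. Let $\chi\in C_c^\infty(B(z,\rho/4))$ be real. By \eqref{ps3}, these terms still scatter after multiplication by $\chi(x/t)$. The term $\chi(x/t)\D G$ scatters by Lemma \ref{source}. Since $\chi\tilde\chi=\chi$, the proof is complete.
\end{proof}

\subsection{Asymptotic decomposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $\Sigma=\{y_0=0,y_1,\dots,y_n\}$ and $m_j=\nu(\{y_j\})$. Then $m_j\geq m_*$ for $j\geq1$. Take cutoffs $\chi_l\in C_c^\infty(\R^d\setminus\Sigma)$, $l\geq1$, tending pointwise to $1$ on $\R^d\setminus\Sigma$. We have
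\[
\|\phi_{\chi_l}-\phi_{\chi_{l'}}\|_2^2=\nu((\chi_l-\chi_{l'})^2).
\]
So $\phi_{\chi_l}$ converges in $L^2$ to some $\phi_+$, and $\|\phi_+\|_2^2=\nu(\R^d\setminus\Sigma)=M-\sum m_j$.

Let $h_{j,\sigma}(y)=\chi_0((y-y_j)/\sigma)$. Then
\[
\limsup_{t\to\infty}\Big\|\phi-e^{it\Delta}\phi_+-\sum_jh_{j,\sigma}(x/t)\phi\Big\|_2\leq\|\phi_+-\phi_{\chi_l}\|_2+\Big\|1-\chi_l-\sum_jh_{j,\sigma}\Big\|_{L^2(\nu)} .
\]
The right side tends to zero if we let $l\to\infty$ and then $\sigma\to0$. Also $\lim_{\sigma\to0}\lim_{t\to\infty}\mu_t(h_{j,\sigma}^2)=m_j$. Choose $\sigma(t)\geq1/t$ tending to zero slowly enough, and put
\[
w_j(t)=h_{j,\sigma(t)}(x/t)\phi(t),\qquad\varrho(t)=t\sigma(t).
\]
These functions are bounded in $H^1$. They satisfy (1), (3), (4), and \eqref{main} with $s=0$.

By \eqref{ps3}, the mass of a fixed free wave in $|x-ty_j|\leq\varrho(t)$ tends to zero. Hence $e^{-it\Delta}w_j(t)\wto0$, and so $e^{-it\Delta}\phi(t)\wto\phi_+$ in $L^2$. By (H1), $\phi_+\in H^1$ and (2) holds. The remainder in \eqref{main} is then bounded in $H^1$, and interpolation gives every $s<1$.
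\end{proof}

\section{On weakly localized states}

\subsection{Waves in a moving half-space}
Let $H_a=\{(t,x):t>0,\ x_1>a(1+t)\}$. Fix an admissible pair $(q,r)$, and let $N_0=L^1L^2+L^{q'}L^{r'}$. Step 1 of the next proof is an incoming/outgoing argument in the manner of Enss \cite{Enss}; compare \cite{Tao04,SSt2}. Moving half-spaces are used in this way in \cite{HJW}. The uniqueness argument in Step 3 is what yields $o(t^{1/2})$.

\begin{prop}\label{half}
Let $a\geq0$ and $\kappa>0$. Let $U\in C([0,\infty);L^2)$ satisfy $\sup_t\|U(t)\|_2\leq K$ and $e^{-it\Delta}U(t)\wto U_+$. Suppose that $(i\partial_t+\Delta)U=F$ in $H_a$, where $F\in N_0$ vanishes outside $H_a$.
\begin{enumerate}
\item[(a)] We have $\|U\|_{L^qL^r(H_{a+2\kappa})}\leq C_\kappa(K+\|F\|_{N_0})$.
\item[(b)] For each $\eta>0$ there is a $\delta=\delta(\eta,\kappa,K)>0$ such that
\[
\|U_+\|_2+\|U(0)\|_{L^2(x_1>a)}+\|F\|_{N_0}\leq\delta\quad\Longrightarrow\quad\|U(1)\|_{L^2(x_1>2a+2\kappa)}\leq\eta .
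\]
\end{enumerate}
The constants do not depend on $a$.
\end{prop}

\begin{proof}
A translation and a Galilean transformation reduce us to $a=0$. Put
\[
z=U-e^{it\Delta}(1_{x_1>0}U(0))-\D F .
\]
The subtracted terms obey the Strichartz estimates and scatter. So it suffices to prove (a) and (b) for $z$. This function solves the free equation in $x_1>0$ and vanishes there at $t=0$. We normalize $\sup\|z(t)\|_2\leq1$ and denote the weak limit of $e^{-it\Delta}z(t)$ by $z_+$. Implicit constants may depend on $\kappa$.

\textbf{Step 1: The outgoing part.} Let $\vartheta(x_1)$ be a cutoff equal to $0$ for $x_1\leq\kappa/4$ and to $1$ for $x_1\geq\kappa/2$. Then
\[
Z:=\vartheta z=\D G,\qquad G=2\partial_1(\vartheta'z)-\vartheta''z .
\]
If $\hat\psi$ is supported in $\xi_1>0$, then $(1-\vartheta)e^{it\Delta}\psi\to0$ in $L^2$, by \eqref{ps3}. Hence
\begin{equation}\label{Zplus}
(\psi,e^{-it\Delta}Z(t))\to(\psi,z_+).
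\end{equation}
Let $P=\pi(\bp_1)$, where $\pi$ is a cutoff equal to $0$ on $(-\infty,\kappa/8]$ and to $1$ on $[\kappa/4,\infty)$. By \eqref{Zplus},
\[
\mathcal R(t):=Z(t)-e^{it\Delta}Pz_+=-i\int_0^te^{i(t-s)\Delta}(1-P)G\,ds+i\int_t^\infty e^{i(t-s)\Delta}PG\,ds,
\]
where the last integral is a weak limit.

Write $\tau=t-s$ and $e^{i\tau\Delta}=e^{i\tau\Delta'}e^{i\tau\partial_1^2}$. The first factor is unitary on $L^2(\R^{d-1})$. In the variable $x_1$, the kernels are constant multiples of
\[
\int e^{i\varphi(\xi)}m(\xi)\,d\xi,\qquad\varphi=(x_1-\tilde x_1)\xi-\tau\xi^2,\qquad\tilde x_1\in[\kappa/4,\kappa/2].
\]
Here $m=1-\pi$ for $0\leq\tau\leq t$, and $m=\pi$ for $\tau<0$. Suppose $x_1\geq\kappa(1+t)$. In both cases, on the support of $m$,
\[
\varphi'\gtrsim x_1+|\tau|\langle\xi\rangle,\qquad|\varphi''|\lesssim\varphi'/\langle\xi\rangle,\qquad\varphi'''=0 .
\]
So each integration by parts gains a factor $\langle\xi\rangle^{-1}(x_1+|\tau|)^{-1}$. The kernels and their spatial derivatives are therefore $O((x_1+|\tau|)^{-l})$ for every $l$. It follows that, for all $j$ and $l$,
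\begin{equation}\label{Rdecay}
\|\partial_1^j\mathcal R(t,x_1,\cdot)\|_{L^2(\R^{d-1})}\leq C_{j,l}\,x_1^{-l}\qquad\text{for }x_1\geq\kappa(1+t).
\end{equation}

\textbf{Step 2: Proof of (a).} The function $\mathcal R$ solves the free equation in $x_1>\kappa/2$. By \eqref{Rdecay}, $\vartheta(x_1-\kappa(1+t))\mathcal R$ solves the Schr\"odinger equation on $\R^d$ with data bounded in $L^2$ and source bounded in $L^1L^2$. So it is bounded in $L^qL^r$. On $H_{2\kappa}$ it equals $z-e^{it\Delta}Pz_+$, and (a) follows.

\textbf{Step 3: Proof of (b).} Suppose that (b) fails. Then there are functions $z_n$ as above with $\|z_{n,+}\|_2\to0$ and $\|z_n(1)\|_{L^2(x_1>2\kappa)}\geq\eta>0$. By \eqref{Rdecay}, there are a bounded sequence $a_n\geq2\kappa$ and a constant $c>0$ such that $\|\mathcal R_n(1,a_n,\cdot)\|_{L^2(\R^{d-1})}\geq c$.

If $d\geq2$, let $v_n$ be the unit vector of $L^2(\R^{d-1})$ in the direction of $\mathcal R_n(1,a_n,\cdot)$. Replace $z_n$ by the scalar function
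\[
(e^{i(t-1)\Delta'}v_n,z_n(t,x_1,\cdot))_{L^2(\R^{d-1})}.
\]
This pairing intertwines the free flows in dimensions $d$ and $1$, and it commutes with $\vartheta$ and $P$. So we may assume that $d=1$, $\|z_{n,+}\|_2\to0$ and $|\mathcal R_n(1,a_n)|\geq c$.

Pass to a subsequence such that $z_n\to z$ weak-$*$ in $L^\infty L^2$. Define $G$ from $z$ as before, and put $Z=\D G$. Then $Z_n(t)\wto Z(t)$ for every $t$. The function $Z$ is bounded and weakly continuous in $L^2$. We have $\mathcal R_n(1)\wto Z(1)$, and by \eqref{Rdecay} the convergence is locally uniform on $[2\kappa,\infty)$. Hence $Z(1)$ does not vanish identically on $(2\kappa,\infty)$.

We show that it does. For $k\in\mathbb C$ let
\[
\hat G(s,k)=\int e^{-ikx}(2ik\vartheta'-\vartheta'')z(s,x)\,dx .
\]
This function is entire in $k$. It and its $k$-derivatives are bounded on compact sets, uniformly in $s$. So
\[
\mathcal H(k)=\int_0^\infty e^{ik^2s}\hat G(s,k)\,ds
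\]
is holomorphic in the open first quadrant, and it is locally $O(1/\im k)$ near the positive real axis.

Let $\psi\in C_c^\infty(0,\infty)$ and $k=\xi+i\sigma$, with $0\leq\sigma\leq1$. Two integrations by parts in $\xi$ give
\[
\Big|\int\psi(\xi)e^{ik^2s}\hat G(s,k)\,d\xi\Big|\lesssim\langle s\rangle^{-2}\|z(s)\|_2,
\]
uniformly in $\sigma$. The same bound holds for any $L^2$ function in place of $z(s)$. By dominated convergence, weak-$*$ convergence and \eqref{Zplus}, in this order,
\begin{align*}
\lim_{\sigma\downarrow0}\int\psi(\xi)\mathcal H(\xi+i\sigma)\,d\xi&=\int_0^\infty\!\!\int\psi\,e^{i\xi^2s}\hat G\,d\xi\,ds\\
&=\lim_n\int_0^\infty\!\!\int\psi\,e^{i\xi^2s}\hat G_n\,d\xi\,ds=i\lim_n\int\psi\,\hat z_{n,+}\,d\xi=0 .
\end{align*}
A holomorphic function that is $O(1/\im k)$ above a real interval, and whose distributional boundary value there is zero, vanishes identically \cite[Section 3.1]{Hor}. Thus $\mathcal H=0$.

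For $k$ in the first quadrant, the Laplace transform $\tilde Z=\int_0^\infty e^{ik^2t}Z(t)\,dt$ lies in $L^2$. It solves $(\partial_x^2+k^2)\tilde Z=\tilde G$, where $\tilde G$ is the Laplace transform of $G$. Hence $\tilde Z=(2ik)^{-1}e^{ik|\cdot|}*\tilde G$. For $x>\kappa/2$ this equals $(2ik)^{-1}e^{ikx}\mathcal H(k)=0$. By uniqueness for the Laplace transform and weak continuity, $Z(t)=0$ on $x>\kappa/2$ for every $t$. This is the desired contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Condition \eqref{Valpha} implies (H3), so Theorem \ref{T1} applies. Let $U$ be $\phi$ or, if $s=1$, one of the derivatives $\partial_j\phi$. Then $U$ is bounded in $L^2$ and $e^{-it\Delta}U(t)\wto U_+$, where $U_+$ is $\phi_+$ or $\partial_j\phi_+$. Fix a unit vector $e$. For $\kappa>0$ and large $T$ put
\[
\Gamma_T(\kappa)=\{(t,x):t>0,\ x\cdot e>\kappa T^\alpha(1+t/T)\}.
\]
The scaling $U\mapsto T^{d/4}U(Tt,\sqrt Tx)$ preserves all the norms in Proposition \ref{half}. Up to a rotation it maps $\Gamma_T(\kappa)$ to $H_a$, with $a=\kappa T^{\alpha-1/2}\geq\kappa$. It maps $\Gamma_T(3\kappa)$ into $H_{a+2\kappa}$.

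\textbf{Step 1: The source is small.} In $\Gamma_T(\kappa)$ write $(i\partial_t+\Delta)U=F_f+F_V$, according to the two terms of \eqref{eq}. We claim that, for a suitable admissible pair $(q,r)$ and every $\kappa>0$,
\begin{equation}\label{Fsmall}
\|F_f+F_V\|_{N_0(\Gamma_T(\kappa))}\to0\qquad(T\to\infty).
\end{equation}
On $\Gamma_T(\kappa)$ we have $|x|>\kappa\max(T^\alpha,t^\alpha)$. So $\|F_V\|_{L^1L^2(\Gamma_T(\kappa))}\to0$, by \eqref{Valpha} and dominated convergence. This proves \eqref{Fsmall} in case (i).

In case (ii), the radial Sobolev inequality \cite{Str} gives $|\phi|\lesssim|x|^{-(d-1)/2}$. Hence $|F_f|\leq W|U|$ on $|x|\geq1$, with $W=C|\phi|^{p_1}$. On $\Gamma_T(\kappa)$ we have $|x|>\kappa\sqrt T(1+t/T)$. Since $(d-1)p_1/2>1$, it follows that
\begin{equation}\label{W1}
\|W\|_{L^1L^\infty(\Gamma_T(\kappa))}\leq C_\kappa T .
\end{equation}
Let $\beta=\frac{d-1}2(p_1-\frac4d)>0$ and $q_*=4+4/\beta$. Define $r_*>d/2$ by $\frac2{q_*}+\frac d{r_*}=2$. For $R\geq1$,
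\[
\|W\|_{L^{r_*}(|x|>R)}\lesssim\|\phi\|_{L^\infty(|x|>R)}^{p_1-2/r_*}\|\phi\|_2^{2/r_*}\lesssim R^{-\beta}.
\]
Therefore
\begin{equation}\label{W2}
\|W\|_{L^{q_*}L^{r_*}(\Gamma_T(\kappa))}\leq C_\kappa T^{1/q_*-\beta/2}\leq C_\kappa T^{-\beta/4}.
\end{equation}
Define $(q,r)$ by $\frac2q=1-\frac1{q_*}$ and $\frac2r=1-\frac1{r_*}$. This pair is admissible, and $\|WU\|_{L^{q'}L^{r'}}\leq\|W\|_{L^{q_*}L^{r_*}}\|U\|_{L^qL^r}$.

Let $X_T(\kappa)=\|U\|_{L^qL^r(\Gamma_T(\kappa))}$. Apply Proposition \ref{half}(a), first with \eqref{W1} and then with \eqref{W2}. For every $\kappa$ and all large $T$ we get
\[
X_T(3\kappa)\leq C_\kappa T,\qquad X_T(3\kappa)\leq C_\kappa\big(1+T^{-\beta/4}X_T(\kappa)\big).
\]
Start from the first bound and apply the second $\lceil4/\beta\rceil$ times. This shows that $X_T(\kappa)$ stays bounded as $T\to\infty$, for every $\kappa$. Now \eqref{W2} gives \eqref{Fsmall}.

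\textbf{Step 2: Conclusion.} The function $v=U-e^{it\Delta}U_+$ has the same source as $U$, and $e^{-it\Delta}v(t)\wto0$. Also $\|v(0)\|_{L^2(x\cdot e>\kappa T^\alpha)}\to0$ as $T\to\infty$. By \eqref{Fsmall} and Proposition \ref{half}(b),
\[
\|v(T)\|_{L^2(x\cdot e>4\kappa T^\alpha)}\to0 .
\]
As $e$ runs over the $2d$ signed coordinate vectors, these half-spaces cover $|x|>4\sqrt d\,\kappa T^\alpha$. Since $\kappa$ is arbitrary, \eqref{radius} follows. For the last assertion take
\[
\phi_{wl}(t)=\chi_0\Big(\frac x{\epsilon(t)t^\alpha}\Big)\big(\phi(t)-e^{it\Delta}\phi_+\big),
\]
where $\epsilon(t)\geq t^{-\alpha}$ tends to zero slowly enough. \qed

\section{Epilogue: spreading solutions and further questions}

\subsection{Proof of Theorem \ref{T3}}
Let $\rho$ be a smooth positive radial function on $\R^3$ with $\rho=|x|$ for $|x|\geq1$. For $L\geq1$ put
\[
\varphi_L=\frac{e^{-\rho/L}}{\sqrt{2\pi L}\,\rho},\qquad V_L=\frac{\Delta\varphi_L}{\varphi_L}-\frac1{L^2}.
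\]
The potential $V_L$ is a polynomial in $1/L$, with smooth real coefficients supported in $|x|\leq1$. Moreover,
\begin{equation}\label{tail}
\|\varphi_L\|_2^2=1+O(1/L),\qquad\|\varphi_L\|^2_{L^2(|x|>R)}=e^{-2R/L}\quad(R\geq1).
\end{equation}
Let $L(t)\geq1$ be smooth, with $0\leq\dot L\leq1$. Set $V(t)=V_{L(t)}$ and
\[
\psi(t)=\varphi_{L(t)}\exp\Big(\frac{i\dot L\rho^2}{4L}+i\int_0^t\frac{ds}{L(s)^2}\Big).
\]
For $|x|\geq1$, direct computation gives $(i\partial_t+\Delta)\psi=-\frac{\ddot L}{4L}|x|^2\psi$. For $|x|\leq1$, the identity $(\Delta-V_L-L^{-2})\varphi_L=0$ removes every term of $(i\partial_t+\Delta-V)\psi$ that has no factor $\dot L$ or $\ddot L$. The remaining terms are $O(L^{-3/2}(\dot L+|\ddot L|))$. Therefore
\begin{equation}\label{err}
\|(i\partial_t+\Delta-V)\psi\|_2\lesssim L|\ddot L|+L^{-3/2}\dot L .
\end{equation}

Let $\delta>0$ be small, $t_0=1$ and $L_0=\delta^{-4}$. Choose $t_n\geq4t_{n-1}$ inductively, so large that
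\[
L_n:=\delta2^{-n}\sqrt{t_n}\geq2L_{n-1},\qquad\omega(t_n)\leq\delta4^{-n}.
\]
Let $L$ increase from $L_{n-1}$ to $L_n$ on $[t_n/2,t_n]$, with $|L^{(j)}|\leq C_jL_nt_n^{-j}$, and let it be constant on the complementary intervals. Then all derivatives of $V$ are bounded. The integral of \eqref{err} over $[0,\infty)$ is
\[
O\Big(\sum_{n\geq1}\frac{L_n^2}{t_n}+L_0^{-1/2}\Big)=O(\delta^2).
\]
So the exact solution with $\phi(0)=\psi(0)=\varphi_{L_0}$ satisfies $\sup_t\|\phi(t)-\psi(t)\|_2=O(\delta^2)$. It also satisfies (H1), because
\[
\frac d{dt}\int|\nabla\phi|^2+V|\phi|^2\,dx=\int\partial_tV\,|\phi|^2dx,\qquad\int_0^\infty\|\partial_tV\|_\infty\,dt\lesssim\int_0^\infty\frac{\dot L}{L^2}\,dt\leq1 .
\]

Since $L(t)=O(\sqrt t)$ as $t\to\infty$, \eqref{tail} and \eqref{ps3} give $e^{-it\Delta}\psi(t)\wto0$. Hence $\|\phi_+\|_2=O(\delta^2)$. On the other hand, $L_n\to\infty$ and $\omega(t_n)\sqrt{t_n}\leq2^{-n}L_n$. By \eqref{tail}, the norm of $\psi(t_n)$ on $|x|>\omega(t_n)\sqrt{t_n}$ tends to $1$. Thus
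\[
\liminf_{n\to\infty}\|\phi(t_n)-e^{it_n\Delta}\phi_+\|_{L^2(|x|>\omega(t_n)\sqrt{t_n})}\geq1-O(\delta^2).
\]
Divide by $\|\varphi_{L_0}\|_2=1+O(\delta^4)$ and take $\delta$ small. \qed

\subsection{Further questions}
We do not know whether \eqref{main} holds with $s=1$. The proof does not exclude waves of vanishing mass and growing frequency that travel between two of the pieces $w_j$. We also obtain no classification of the $w_j$. Each may contain several solitons with the same limiting velocity. Finally, the example of Theorem \ref{T3} depends explicitly on time. We do not know whether the weakly localized part of a radial solution can spread for the cubic equation in $\R^3$.

\end{document}
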